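\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[top=1.3in,bottom=1.1in,left=1.3in,right=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\scU}{\mathscr{U}}
\newcommand{\scV}{\mathscr{V}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\cCFK}{\mathcal{CFK}}
\newcommand{\CF}{\mathit{CF}}
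\newcommand{\HF}{\mathit{HF}}
\newcommand{\grw}{\operatorname{gr}_{\mathbf w}}
\newcommand{\grz}{\operatorname{gr}_{\mathbf z}}
\renewcommand{\d}{\partial}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sign}{sign}

\title{An infinite-rank summand in the intersection of the bipolar filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the smooth knot concordance group has a direct summand isomorphic to $\Z^\infty$ which lies in every term of the bipolar filtration of topologically slice knots. The knots spanning it have unbounded slice genus.
\end{abstract}

\maketitle

\section{Introduction}

The subgroup $\cT$ of topologically slice knots in the smooth concordance group $\cC$ records the difference between the smooth and topological categories in dimension four. To organize it, Cochran, Harvey and Horn \cite{CHH} introduced the \emph{bipolar filtration}
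\[
\cT\supseteq \cT_0\supseteq \cT_1\supseteq \cdots .
\]
Roughly, a knot lies in $\cT_m$ if it bounds disks in both a positive and a negative definite $4$-manifold, whose second homology is carried by surfaces lying $m$ steps down the derived series of the disk complement.

The successive quotients of this filtration are large. The first two were shown to be nontrivial in \cite{CHH}. Cochran and Horn \cite{CH} proved that $\cT_0/\cT_1$ has infinite rank, and Chen \cite{Chen} found $(\Z/2)^\infty$ in it. Cha and Kim \cite{CK} proved that $\cT_m/\cT_{m+1}$ has infinite rank for all $m\ge 2$; nontriviality for links had been established by Cha and Powell \cite{CP}.

These results give no information about the intersection $\cT_\omega=\bigcap_m \cT_m$. Cha and Kim \cite[Section 1]{CK} single out the determination of $\cT_\omega$, and in particular its nontriviality, as one of the two fundamental problems about the filtration. The difficulty is that the usual invariants vanish there. The invariants $\tau$, $\varepsilon$, $\nu^+$ and $\Upsilon$ are zero on $\cT_0$, and hence so are the homomorphisms which produce the $\Z^\infty$ summands of $\cT$ in \cite{Hom,OSS,DHSTmore}. The obstructions from correction terms of branched covers vanish on $\cT_1$. So one may also ask the stronger question of whether any homomorphism $\cC\to\Z$ is nonzero on $\cT_\omega$. We show that there are infinitely many independent ones.

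Let $\sigma_1,\sigma_2$ be the first two right-handed generators of the $4$-strand braid group, and set $p=\sigma_2^2$ and $q=\sigma_1^2$. For $n\ge 2$, let $L_n$ be the plat closure of
\begin{equation}\label{eq:braid}
\beta_n=(p\,q^{-1}p^{-1}q^{-1})^n\,p\,q^{n}p^{-1}.
\end{equation}
This is a two-bridge link. Write $\gamma$ for the component formed by strands $1$ and $2$, and $O$ for the other. Both are unknotted. Let $K_n$ be the image of $O$ in $S^3_{-1}(\gamma)\cong S^3$.

\begin{thm}\label{thm:main}
The knots $K_n$ lie in $\cT_\omega$. There are homomorphisms $\theta_j\colon\cC\to\Z$ for $j\ge1$, only finitely many of which are nonzero on any given knot, such that
\[
\theta_j(K_n)=\begin{cases}1& j=n-1,\\ 0&\text{otherwise.}\end{cases}
\]
Consequently $\cC$ has a direct summand isomorphic to $\Z^\infty$ which is contained in $\cT_\omega$ and spanned by the $K_n$.
\end{thm}

The standard source of elements of $\cT_\omega$ is the satellite construction of \cite[Proposition 3.3]{CHH}. For example, it places the untwisted Whitehead double of any $0$-bipolar knot in $\cT_\omega$. Our second result shows that $\cT_\omega$ is far from being generated by such knots. Let $\cC_c\subseteq\cC$ be the subgroup generated by knots of unknotting number at most $c$.

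\begin{thm}\label{thm:size}
\begin{enumerate}
\item The slice genus satisfies $g_4(K_n)\ge n-3$. In particular it is unbounded on $\cT_\omega$.
\item For every $c$, the knots $K_n$ with $n>2c$ span a $\Z^\infty$ direct summand of $\cC/\cC_c$, and hence of $\cT_\omega/(\cT_\omega\cap\cC_c)$.
\end{enumerate}
\end{thm}

All Whitehead doubles lie in $\cC_1$. More generally, a pattern of winding number zero can be trivialized by crossing changes in the solid torus. So all satellites formed from a fixed finite set of such patterns lie in a single $\cC_c$.

Our strategy is taken from the work of Hendricks, Hom, Stoffregen and Zemke \cite{HHSZquotient} on the homology cobordism group modulo Seifert spaces. They construct knots whose Floer complexes, the \emph{box complexes}, are locally trivial if the involution $\iota_K$ is forgotten, but in which $\iota_K$ moves the tower generator by a torsion class of high order. They then use the involutive surgery formula and the standard complexes of \cite{DHST} to prove linear independence. This feature of $\iota_K$ is compatible with bounding disks in definite manifolds, because the two $\mathrm{spin}^c$ structures on $\overline{\CP}{}^2$ which give local maps are exchanged by conjugation. The knots of \cite{HHSZquotient} are sums of torus knots and are not topologically slice, so we need a different construction. The proof of Theorem~\ref{thm:main} has three steps:
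\begin{enumerate}
\item We show that $K_n$ bounds disks with infinite cyclic complement group in definite manifolds of both signs. This uses the fact that the powers of $q$ conjugated by $p$ in \eqref{eq:braid} add up to zero.
\item We show that the complex of $K_n$ behaves like a box complex of size $n$. This uses the fact that the signs of those powers do not cancel, so that $L_n$ is an alternating link with large signature.
\item We turn the involutive knot Floer complex into an almost iota-complex, compatibly with connected sums, by setting $\scU=\scV=u$ and dividing the differential by $u$. The homomorphisms $\theta_j$ count arrows in the resulting standard complex.
\end{enumerate}

\begin{rem}
The map $\iota_K$ was used to prove independence of knots with trivial non-involutive invariants by Hom, Kang, Park and Stoffregen \cite{HKPS} and by Kang and Park \cite{KP}. The specialization $\scU=\scV$ is the unoriented knot Floer homology of \cite{OSSunoriented}, and its involutive version appears in \cite{BKST}. Dividing a differential by a parameter is the d\'ecalage construction of Berthelot and Ogus \cite{BO}. The equivariant self-linking which we arrange to vanish is the function of Kojima and Yamasaki \cite{KY}.
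\end{rem}

The negative definite manifold we use for $K_n$ has $b_2=1$, while the positive definite one has $b_2=n$. We do not know whether a summand can be spanned by knots for which both have $b_2=1$.

\subsection*{Organization}
Section~\ref{sec:background} collects the definitions and results that we quote. Section~\ref{sec:bipolar} proves that $K_n\in\cT_\omega$. Section~\ref{sec:computation} computes the part of the involutive knot Floer complex of $K_n$ that we need. Section~\ref{sec:homs} constructs the $\theta_j$ and completes the proofs of both theorems.

\section{Background on bipolarity and involutive Floer homology}\label{sec:background}

All manifolds are smooth, compact and oriented, and $\bF$ is the field with two elements. The right-handed trefoil has signature $-2$.

\subsection{The bipolar filtration}

\begin{define}[\cite{CHH}]
A knot $K$ is \emph{$m$-positive} if it bounds a disk $\Delta$ in a simply connected, positive definite $4$-manifold $M$ with $\d M=S^3$, such that $H_2(M)$ has a basis of disjointly embedded closed surfaces in $M\setminus\Delta$ whose fundamental groups map into the $m$th derived subgroup of $\pi_1(M\setminus \Delta)$. Using negative definite $M$ instead defines \emph{$m$-negative} knots. A knot with both properties is \emph{$m$-bipolar}, and $\cT_m\subseteq\cT$ consists of the classes of $m$-bipolar knots.
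\end{define}

\subsection{Involutive knot Floer homology}\label{subsec:knots}

Let $R=\bF[\scU,\scV]$ and $U=\scU\scV$. The complex $\cCFK(K)$ is finitely generated and free over $R$. It has gradings $\grw$ and $\grz$, in which $\scU$ has degree $(-2,0)$ and $\scV$ has degree $(0,-2)$. Put
\[
A=\tfrac12(\grw-\grz),\qquad \delta=\grw-A .
\]
Then $\scU$, $\scV$ and $\d$ all lower $\delta$ by one. After inverting $\scU$ and $\scV$, the homology is free of rank one. We always use a \emph{reduced} model, meaning that $\d\equiv0$ modulo $(\scU,\scV)$.

Let $\Phi$ and $\Psi$ be the chain maps obtained by differentiating the matrix of $\d$ with respect to $\scU$ and $\scV$. Hendricks and Manolescu \cite{HM} define a chain map $\iota_K$ which exchanges $\scU$ with $\scV$ and $\grw$ with $\grz$. It has the following properties \cite{HM,ZemConnected}.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} $\iota_K^2\simeq\id+\Phi\Psi$.
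\item\label{K2} The pair $(\cCFK(K\#K'),\iota_{K\#K'})$ is homotopy equivalent to $\cCFK(K)\otimes_R\cCFK(K')$ with the map $(\iota_K\otimes\iota_{K'})\circ(\id+\Psi\otimes\Phi)$.
\item\label{K3} A concordance induces bigrading-preserving chain maps in both directions. They commute with $\iota_K$ up to skew-equivariant homotopy, and are quasi-isomorphisms after inverting $\scU$ and $\scV$.
\end{enumerate}

Let $A_0(K)$ be the summand of $\cCFK(K)$ with $A=0$, regarded as a complex over $\bF[U]$. The invariant $\underline V_0(K)$ is defined by declaring $-2\underline V_0(K)$ to be the largest grading of an $\iota_K$-invariant, $U$-nontorsion class in $H_*(A_0(K))$. Juh\'asz and Zemke \cite{JZ} prove that
\begin{equation}\label{eq:JZ}
\underline V_0(K)\le\left\lceil\frac{g_4(K)+1}{2}\right\rceil .
\end{equation}

\subsection{Standard complexes}\label{subsec:standard}

Let $a_i\in\{\pm\}$ and $b_i\in\Z\setminus\{0\}$. The \emph{standard complex} $C(a_1,b_2,\dots,a_{2m-1},b_{2m})$ of \cite{DHST} is free over $\bF[U]$ on $t_0,\dots,t_{2m}$. It carries a differential and a map $\omega=\id+\iota$, whose nonzero values on generators are
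\[
\begin{aligned}
\omega t_i&=t_{i-1} &&\text{if } a_i=+, &\qquad \d t_i&=U^{b_i}t_{i-1}&&\text{if } b_i>0,\\
\omega t_{i-1}&=t_{i} &&\text{if } a_i=-, &\qquad \d t_{i-1}&=U^{-b_i}t_{i}&&\text{if } b_i<0.
\end{aligned}
\]
It has a $\Z$-grading in which $t_0$ has degree $0$ and $U$ has degree $-2$. For $j\geq 1$, define
\[
\phi_j=\#\{i: b_i=j\}-\#\{i:b_i=-j\}.
\]
Tensor products are given the map $\iota\otimes\iota$. For complexes with $\d\equiv0$ modulo $U$, an \emph{almost local map} is a grading-preserving chain map which commutes with $\iota$ modulo $U$ and is a quasi-isomorphism after inverting $U$.

\begin{thm}[{\cite[Sections 6 and 7]{DHST}; see also \cite{Ros}}]\label{thm:DHST}
If $S$ and $S'$ are standard complexes, then there is a standard complex $S''$ admitting almost local maps to and from $S\otimes S'$. It satisfies $\phi_j(S'')=\phi_j(S)+\phi_j(S')$ for all $j$.
\end{thm}

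\subsection{The surgery formulas}

We use two surgery formulas. The first is the involutive one.

\begin{prop}[{\cite[Theorem 1.6]{HHSZsurgery}}]\label{prop:HHSZ}
For $N>0$, the pair $(\CF^-(S^3_N(K),[0]),\iota)$ is locally equivalent to $(A_0(K),\iota_K)$, up to an overall grading shift. That is, there are grading-preserving chain maps in both directions which commute with the involutions up to homotopy and are quasi-isomorphisms after inverting $U$.
\end{prop}

The second concerns a link $L=O\cup\gamma$ with unknotted components and linking number zero. Let $\cL$ be a reduced model for its link Floer complex \cite{OSLinks} over $R[\scU_2,\scV_2]$, where $\scU,\scV$ belong to $O$ and $\scU_2,\scV_2$ belong to $\gamma$. It has gradings $(\grw,A_1,A_2)$. The variables $\scU,\scV,\scU_2,\scV_2$ have degrees $(-2,-1,0)$, $(0,1,0)$, $(-2,0,-1)$ and $(0,0,1)$, respectively. We recall four standard facts; see \cite{OSLinks,ZemBordered,CZZ}.
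\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} Multiplication by $\scU\scV$ is chain homotopic to multiplication by $\scU_2\scV_2$.
\item\label{L2} Setting $\scV_2=1$ gives the complex of $O$ with an extra basepoint. This is homotopy equivalent to $\Cone(\scU_2+\scU\scV\colon R[\scU_2]\to R[\scU_2])$, with generators in $A_1=0$ and $\grw=-1,0$.
\item\label{L3} There is a self-equivalence of $\cL$ which exchanges $\scU\leftrightarrow\scV$ and $\scU_2\leftrightarrow\scV_2$, negates $A_1$ and $A_2$, and preserves $\grw-A_1-A_2$.
\item\label{L4} If $L$ has a connected alternating diagram, then every generator of $\cL$ satisfies $\grw=A_1+A_2+(\sign(L)-1)/2$ \cite[Theorem 1.3]{OSLinks}.
\end{enumerate}

Let $\bA_s\subseteq\cL$ and $\bB_s\subseteq\scV_2^{-1}\cL$ be the summands with $A_2=s$. Both are free over $R$. By \ref{L2} we have $\bB_s\simeq R$, and we write $b_s$ for the generator. Let $v\colon\bA_s\to\bB_s$ be the inclusion. The link surgery formula also provides a map $h\colon\bA_s\to\bB_{s-1}$. It is the inclusion into the $A_2=s$ summand of $\scU_2^{-1}\cL$, followed by an $R$-linear homotopy equivalence. Set
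\[
\bX=\Cone\Big(v+h\colon\bigoplus_{s\in\Z}\bA_s\to\bigoplus_{s\in\Z}\bB_s\Big).
\]
We grade $\bX$ by $A=A_1$ and by $\grw$, where $\grw$ is shifted by $1-s(s+1)$ on $\bA_s$ and by $-s(s+1)$ on $\bB_s$.

\begin{prop}[\cite{MO,ZemBordered}]\label{prop:MO}
Let $K$ be the image of $O$ in $S^3_{-1}(\gamma)$.
\begin{enumerate}
\item\label{MO1} There is a bigraded homotopy equivalence $\bX\simeq\cCFK(K)$ over $R$.
\item\label{MO2} Let $N$ be large and odd, and let $\bX_0\subseteq\bX$ be the summand with $A=0$. Then $H_*(\bX_0)\cong\HF^-(S^3_N(K),[0])$ up to a grading shift. Under this isomorphism, $b_s$ is the image of the generator under
\[
F_{W_\gamma,\frt_s}\colon\HF^-(S^3_N(O),[0])\to\HF^-(S^3_N(K),[0]).
\]
Here $W_\gamma$ is the cobordism given by a $(-1)$-framed $2$-handle along $\gamma$. The $\mathrm{spin}^c$ structure $\frt_s$ restricts to $[0]$, and $c_1(\frt_s)$ takes the value $2s+1$ on a fixed generator of $H_2(W_\gamma)$.
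\end{enumerate}
\end{prop}

Part \eqref{MO1} is the version of the link surgery formula in which one component is left unsurgered \cite{ZemBordered}; it underlies the satellite formula of \cite{CZZ}. Part \eqref{MO2} is \cite[Theorems 1.1 and 14.3]{MO} for the framing $(N,-1)$, truncated in the direction of $O$. Indeed, in the $\mathrm{spin}^c$ structure $[0]$ the grading $A_1$ runs over $N\Z$, and for large $N$ everything except $\bX_0$ cancels. These results are stated with completed coefficients. Our complexes are finite dimensional in each grading, so we may use direct sums.

\section{Bipolarity of the knots $K_n$}\label{sec:bipolar}

In this section we compute the signature of $L_n$ and construct the two disks bounded by $K_n$.

\begin{lem}\label{lem:signature}
The link $L_n$ has linking number zero, has a connected alternating diagram, and satisfies $\sign(L_n)=1-2n$.
\end{lem}

\begin{proof}
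Up to sign, the linking number is the exponent sum of $p$ in $\beta_n$, which is zero. Write $\beta_n=\sigma_2^{e_1}\sigma_1^{e_2}\cdots\sigma_2^{e_m}$. The sequence $(e_i)$ consists of $n$ copies of $(2,-2,-2,-2)$ followed by $(2,2n,-2)$.

Orient $L_n$ so that the strands in each twist region are antiparallel. Then $L_n$ bounds a linear plumbing of unknotted annuli, of which the $i$th has $e_i$ right-handed half twists \cite[Chapter 12]{BZ}. The symmetrized Seifert matrix is tridiagonal, with diagonal entries $e_i$ and adjacent entries $\pm1$. Its pivots are $d_1=e_1$ and $d_i=e_i-1/d_{i-1}$. Since $|e_i|\ge2$, induction shows that $|d_i|>1$ and that $d_i$ has the sign of $e_i$. So the matrix is nonsingular, with signature $-2n+1$. Finally, a two-bridge link with nonzero determinant has a connected alternating diagram.
\end{proof}

The next lemma is the usual tubing argument.

\begin{lem}\label{lem:tubing}
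Let $W$ be a $4$-manifold with $\pi_1(W)\cong\Z$. Suppose that the equivariant intersection matrix of $e_1,\dots,e_r\in\pi_2(W)$ over $\Z[T^{\pm1}]$ is $\pm I$. Then the images of the $e_i$ in $H_2(W)$ are represented by disjointly embedded surfaces whose fundamental groups map trivially to $\pi_1(W)$.
\end{lem}

\begin{proof}
Represent the $e_i$ by generically immersed spheres. Resolve each self-intersection with trivial group element, by replacing the two local sheets with an annulus. For $a\neq0$, the coefficient of $T^a$ in $e_i\cdot e_i$ is the signed count of double points with group element $T^{\pm a}$, and it vanishes. So the remaining self-intersections, and likewise the intersections between distinct spheres, occur in pairs with opposite signs and equal group elements.

Remove each pair by tubing one sheet along an arc in the other, using disjoint arcs. The fundamental groups of the resulting surfaces are generated by loops of four kinds: cores of the annuli, double point loops with trivial group element, meridians of the tubes, and Whitney circles of the pairs. All of these are null-homotopic in $W$.
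\end{proof}

\begin{prop}\label{prop:bipolar}
The knot $K_n$ has Alexander polynomial $1$ and lies in $\cT_\omega$.
\end{prop}

\begin{proof}
Delete the last letter $q^{-1}$ from each of the $n$ blocks in \eqref{eq:braid}. This leaves
\[
(pq^{-1}p^{-1})^n\,pq^np^{-1}=1,
\]
whose plat closure $O\cup\gamma_0$ is an unlink. At the position of the $i$th deleted letter, let $D_i$ be a small horizontal disk meeting strands $1$ and $2$, and let $c_i=\d D_i$. Performing $+1$ surgery on $c_i$ inserts a left-handed full twist, which restores the deleted letter. It does not change the framing of $\gamma_0$, because $c_i$ and $\gamma_0$ have linking number zero.

Let $M$ be obtained from $B^4$ by attaching a $(-1)$-framed $2$-handle along $\gamma_0$ and $(+1)$-framed $2$-handles along $c_1,\dots,c_n$. Then $(\d M,O)\cong(S^3,K_n)$. Let $\Delta\subset B^4\subset M$ be the standard disk bounded by $O$. Its exterior $W$ is obtained from $S^1\times B^3$ by attaching $2$-handles along null-homotopic curves. Hence $\pi_1(W)\cong\Z$, and $\pi_2(W)$ is free over $\Z[T^{\pm1}]$ on the handles. The intersection form is the equivariant linking matrix of the framed link $\gamma_0\cup c_1\cup\dots\cup c_n$ in $S^3\setminus O$.

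We claim that this matrix is diagonal, with entries $(-1,1,\dots,1)$. The disks $D_i$ are disjoint from each other and from $O$, and $\gamma_0$ also bounds a disk in $S^3\setminus O$. This determines all entries except those pairing $\gamma_0$ with $c_i$. The curve $\gamma_0$ meets $D_i$ in two points of opposite sign. So the remaining entry is a unit times $1-T^{\ell}$, where $\ell$ is the linking number with $O$ of the loop formed by an arc in $D_i$ and the part of $\gamma_0$ above $D_i$. Up to sign, $\ell$ is the exponent sum of $p$ in the part of the braid above $D_i$. This is zero, which proves the claim.

The form of $W$ presents the Alexander module of $K_n$, so $K_n$ has Alexander polynomial $1$. It is therefore topologically slice \cite{FQ}.

The disks $D_i$ and the cores of the corresponding handles give disjoint $(+1)$-spheres in $W$. Blowing them down gives a simply connected manifold $M_-$ with $\d M_-=S^3$, which still contains $\Delta$. The exterior of $\Delta$ in $M_-$ has fundamental group $\Z$ and equivariant form $\langle-1\rangle$. Similarly, a disk bounded by $\gamma_0$ in $S^3\setminus O$ gives a $(-1)$-sphere in $W$. Blowing down this sphere instead gives a manifold $M_+$, in which the exterior of $\Delta$ has fundamental group $\Z$ and equivariant form $I_n$.

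In both cases the given basis maps to a basis of $H_2(M_\pm)$. By Lemma~\ref{lem:tubing}, $K_n$ is $m$-negative and $m$-positive for every $m$.
\end{proof}

\section{Computation of the involutive complex of $K_n$}\label{sec:computation}

We now apply Proposition~\ref{prop:MO} to $L=L_n$. For a complex $C$ over $R$, write $C^u$ for the complex over $\bF[u]$ obtained by setting $\scU=\scV=u$. It retains the grading $\delta$, in which $u$ has degree $-1$. It also retains the \emph{parity} $\grw\bmod 2$, in which $u$ is even. All bases below are homogeneous for both.

\subsection{The mapping cone}

On $\cL$, put $\delta=\grw-A_1$. By Lemma~\ref{lem:signature} and \ref{L4}, every generator $x$ has
\begin{equation}\label{eq:thin}
\delta(x)=A_2(x)-n .
\end{equation}
Thus a monomial $\scU^a\scV^b\scU_2^i\scV_2^jx$ with $A_2=s$ has $\delta=s-n-(a+b+i+j)$. Taking the grading shifts into account, we find that in $\bX$,
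\begin{equation}\label{eq:bounds}
\bA_s\text{ is supported in }\delta\le 1-n-s^2,\qquad\text{and}\qquad \delta(b_s)=-s(s+1).
\end{equation}

By \ref{L1}, both $\scU_2$ and $\scV_2$ act invertibly on $u^{-1}H_*(\cL^u)$. Hence $v$ and $h$ become quasi-isomorphisms after setting $\scU=\scV=u$ and inverting $u$. In particular $H_*(\bA_s^u)$ has rank one.

\begin{lem}\label{lem:A0}
The complex $\bA_0^u$ is homotopy equivalent to a free complex with basis $t,y_1,z_1,\dots,y_r,z_r$, all lying in grading $\delta=1-n$ of $\bX$, with $\d t=0$ and $\d y_i=uz_i$.
\end{lem}

\begin{proof}
Let $\bar\cL=\cL/(\scU,\scV)$. Grade it by the total degree $d$ in $\scU_2$ and $\scV_2$. All generators have the same value of $\grw-A_1-A_2$, so $\d$ raises $d$ by exactly one. Let $E=\bA_0^u/u$, which is the summand of $\bar\cL$ with $A_2=0$. We show that $H_*(E)$ is supported in $d=0$.

The complex $\bar\cL/\scU_2$ over $\bF[\scV_2]$ is a direct sum of free generators and of pairs $y\mapsto\scV_2z$. Setting $\scV_2=1$ preserves $\delta$. So by \ref{L2} there are two free generators, with $\delta=0$ and $\delta=-1$. By \eqref{eq:thin} they have $A_2=n$ and $A_2=n-1$. Therefore the homology of $\bar\cL/\scU_2$ in degrees $d\ge1$ is supported in $A_2\ge n$. By \ref{L3}, the homology of $\bar\cL/\scV_2$ in degrees $d\ge1$ is supported in $A_2\le -n$.

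In degrees $d\ge1$, the complex $\bar\cL/\scU_2\scV_2$ is the direct sum of these two complexes. Restricting to $A_2=0$, we conclude that $H_d(E/\scU_2\scV_2E)=0$ for $d\ge2$. By \ref{L1}, multiplication by $\scU_2\scV_2$ is null-homotopic on $E$. So the connecting map
\[
H_{d+1}(E/\scU_2\scV_2E)\to H_d(E)
\]
is surjective, and $H_d(E)=0$ for $d\ge1$.

It follows that a reduced model for $\bA_0^u$ has finitely many generators, all in grading $\delta=1-n$ of $\bX$. Its differential is then $u$ times a matrix over $\bF$. Since its homology has rank one, it has the stated form.
\end{proof}

\begin{prop}\label{prop:complex}
Let $C=\cCFK(K_n)$. The generators of $C^u$ with $\delta\ge1-n$ span a subcomplex. It has a basis consisting of
\begin{itemize}
\item even cycles $b_s$ in grading $\delta=-s(s+1)$, one for each $s$ with $s(s+1)\le n-1$;
\item an odd element $t$ in grading $\delta=1-n$, with $\d t=u^n(b_0+b_{-1})$;
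\item pairs $y_i,z_i$ in grading $\delta=1-n$, with $\d y_i=uz_i$.
\end{itemize}
The class of $b_0$ in $H_*(C^u)$ is nontorsion. Moreover, $b_0$ and $b_{-1}$ are the images of cycles in $C$ of bigrading $(0,0)$.
\end{prop}

\begin{proof}
Let $\bX'\subseteq\bX^u$ be the subcomplex consisting of $\bA_0^u$ and all the $\bB_s^u$. Replace $\bA_0^u$ by the model of Lemma~\ref{lem:A0}, and each $\bB_s^u$ by $\bF[u]\cdot b_s$. The maps $v$ and $h$ lower $\delta$ by one and are quasi-isomorphisms after inverting $u$. Hence
\[
v(t)=u^nb_0,\qquad h(t)=u^nb_{-1},\qquad v(z_i)=h(z_i)=0 .
\]
Also $(v+h)(y_i)=u^nw_i$, where $w_i$ is an $\bF$-linear combination of $b_0$ and $b_{-1}$. Replace $z_i$ by $z_i+u^{n-1}w_i$. Then $\bX'$ becomes the direct sum of the complex $G$ described in the statement and of free summands generated in gradings $\delta\le-n$.

By \eqref{eq:bounds}, the quotient $\bX^u/\bX'$ is supported in $\delta\le-n$. So the map $G\to\bX^u\simeq C^u$ induces an isomorphism on homology modulo $u$ in gradings $\delta\ge1-n$. Both $G$ and $C^u$ are reduced. The map therefore identifies $G$ with the span of the generators of $C^u$ in those gradings.

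After inverting $u$, the map $v+h$ sends the generator of $H_*(\bA_s^u)$ to the sum of a unit multiple of $b_s$ and a unit multiple of $b_{s-1}$. Its cokernel is thus free on $b_0$, so $b_0$ is nontorsion. The last assertion holds because $b_0$ and $b_{-1}$ are cycles of bigrading $(0,0)$ in $\bX$.
\end{proof}

\subsection{The involution}

We determine the action of $\iota_K$ on the top of the complex by passing to a large surgery.

\begin{prop}\label{prop:involution}
No $U$-nontorsion class in $H_*(A_0(K_n))$ of grading at least $2-n$ is invariant under $\iota_K$. In particular $\iota_K(b_0)\ne b_0$, and $\underline V_0(K_n)\ge\lfloor n/2\rfloor$.
\end{prop}

\begin{proof}
Let $N$ be large and odd. Use Proposition~\ref{prop:MO}\eqref{MO2} to identify $\HF^-(S^3_N(K_n),[0])$ with $H_*(\bX_0)$. On $\bX_0$ we have $\grw=\delta$. By \eqref{eq:bounds}, the homology in gradings at least $2-n$ has a basis consisting of the classes $U^jb_s$ which lie in those gradings. Each of these is nontorsion, since $W_\gamma$ is negative definite.

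Cobordism maps are invariant under conjugation \cite[Theorem 3.6]{OSTriangles}, meaning that $\iota_*\circ F_{W_\gamma,\frt}=F_{W_\gamma,\bar\frt}\circ\iota_*$. Here $\bar\frt_s=\frt_{-1-s}$, and $\iota_*$ is the identity for the lens space $S^3_N(O)$. Therefore
\[
\iota_*(U^jb_s)=U^jb_{-1-s}.
\]
This permutation of the basis has no fixed points. So an invariant homogeneous class of grading at least $2-n$ is a sum of an even number of basis elements. Since $U^{-1}H_*(\bX_0)$ has dimension at most one in each grading, such a class is torsion.

Proposition~\ref{prop:HHSZ} gives a map from $H_*(A_0(K_n))$ to $H_*(\bX_0)$ which intertwines the involutions and preserves nontorsion classes. It preserves our gradings, because the top nontorsion class has grading $0$ on both sides. This proves the first claim. The others follow from it, since $b_0$ is a nontorsion cycle of grading $0\geq 2-n$.
\end{proof}

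\section{Concordance homomorphisms from almost iota-complexes}\label{sec:homs}

\subsection{Ungraded almost iota-complexes}

The complexes we will associate to knots do not have the gradings assumed in \cite{DHST}. So we first extend the classification by standard complexes to an ungraded setting. Let $\Lambda=\bF[[u]]$.

\begin{define}
An \emph{ungraded almost iota-complex} consists of the following data:
\begin{itemize}
\item a finitely generated free $\Lambda$-module $D$, with a differential satisfying $\d D\subseteq uD$ and $H(D)/\mathrm{torsion}\cong\Lambda$;
\item an endomorphism $\omega$ of $D/uD$ with $\omega^2=0$.
\end{itemize}
A \emph{local map} is a chain map which commutes with $\omega$ modulo $u$ and induces an isomorphism on $H/\mathrm{torsion}$. Two complexes are \emph{locally equivalent} if there are local maps in both directions.
\end{define}

On a tensor product we define $\omega$ by $\id+\omega=(\id+\omega)\otimes(\id+\omega)$. A tensor product of local maps is local. We regard standard complexes as ungraded almost iota-complexes by setting $U=u$ and completing. The proof below uses the functorial filtration method of Gelfand and Ponomarev \cite{GP}.

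\begin{prop}\label{prop:classification}
Every ungraded almost iota-complex $D$ is locally equivalent to a unique standard complex.
\end{prop}

\begin{proof}
Choose a basis $x,y_i,z_i$ of $D$ with $\d x=0$ and $\d y_i=u^{m_i}z_i$. Let $V=D/uD$. Let $B_r\subseteq V$ consist of the reductions of those $z$ with $u^rz\in\d D$. Let $Z_r\subseteq V$ consist of the reductions of those $y$ with $\d y\in u^{r+1}D$. These subspaces stabilize for large $r$, and we have two flags
\begin{align*}
\cF&\colon\quad 0\subseteq\im\omega\subseteq\ker\omega\subseteq V,\\
\cG&\colon\quad 0=B_0\subseteq B_1\subseteq\dots\subseteq B_\infty\subseteq Z_\infty\subseteq\dots\subseteq Z_1\subseteq Z_0=V .
\end{align*}
Call the successive quotients \emph{steps}. We label them by their positions in the flags, so that steps of different complexes can be compared. We write a step $\rho$ as $E(\rho)/E'(\rho)$.

The steps $\ker\omega/\im\omega$ and $Z_\infty/B_\infty$ are called \emph{terminal}; the latter is spanned by $x$. Every other step $\rho$ has a partner $\tilde\rho\neq\rho$, to which it is canonically isomorphic. Namely, $\omega$ identifies $V/\ker\omega$ with $\im\omega$, and $u^{-r}\d$ identifies $Z_{r-1}/Z_r$ with $B_r/B_{r-1}$. Write $v\to_\rho v'$ if $v\in E(\rho)$ and $v'\in E(\tilde\rho)$ have corresponding classes. Using the basis, one sees that for $\rho=Z_{r-1}/Z_r$ this holds exactly when $v$ and $v'$ have lifts $y$ and $z$ with $\d y=u^rz$. Local maps preserve the flags and the relations $\to_\rho$, and they induce isomorphisms on $Z_\infty/B_\infty$.

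A \emph{word} is a sequence of steps $\rho_0,\dots,\rho_m$, taken from $\cF$ for even indices and from $\cG$ for odd indices, of which exactly the last is terminal. We define two kinds of paths for a word.
\begin{itemize}
\item A \emph{vector path} is a sequence $v_0,\dots,v_m\in V$ such that $v_0\in Z_\infty\setminus B_\infty$, $v_i\to_{\rho_i}v_{i+1}$ for $i<m$, and $v_m\in E(\rho_m)$.
\item A \emph{covector path} is a sequence $\lambda_0,\dots,\lambda_m\in V^*$ such that $\lambda_0$ vanishes on $B_\infty$ but not on $Z_\infty$, $\lambda_i(v)=\lambda_{i+1}(v')$ whenever $v\to_{\rho_i}v'$, and $\lambda_m$ vanishes on $E'(\rho_m)$.
\end{itemize}
Note that $v_i\in E(\rho_i)$ and $\lambda_i(E'(\rho_i))=0$ for every $i$. We say that $D$ \emph{realizes} a word if it has paths of both kinds.

\smallskip
\emph{Step 1: locally equivalent complexes cannot realize different words.}
Suppose that $D$ realizes $(\rho_i)$ and $D'$ realizes $(\rho_i')$, and let $k$ be the first index at which the words differ. Push a vector path for $(\rho_i)$ into $D'$ by a local map. Pair it with a covector path for $(\rho_i')$. We get
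\[
1=\lambda_0(v_0)=\dots=\lambda_k(v_k).
\]
Thus $E(\rho_k)\not\subseteq E'(\rho'_k)$ in $D'$, so $\rho_k$ is not below $\rho_k'$ in the flag. By symmetry it is not above $\rho'_k$ either, which is a contradiction.

\smallskip
\emph{Step 2: $D$ realizes some word.}
Call a pair of subspaces $P\subset Q$ of $V$ a \emph{line} if $\dim Q/P=1$. Given a line and one of the flags, there is a unique step $\rho=E/E'$ with $Q\cap E\not\subseteq P$ and $Q\cap E'\subseteq P$. The pair
\[
(P\cap E)+E'\subset(Q\cap E)+E'
\]
is again a line. If $\rho$ is not terminal, we can transport it to a line between $E'(\tilde\rho)$ and $E(\tilde\rho)$. Start with $(P_0,Q_0)=(B_\infty,Z_\infty)$ and apply this operation repeatedly, using $\cF$ and $\cG$ alternately, until a terminal step appears. This produces steps $\rho_i$ and lines $(P_i,Q_i)$.

We claim that if $i<j$ have the same parity, then $Q_i\subseteq P_j$ or $Q_j\subseteq P_i$. For $i\ge1$ the $i$th line is contained in the step $\tilde\rho_{i-1}$, and the zeroth line is the terminal step of $\cG$. If the two lines are contained in different steps, the claim is clear. Otherwise $i\ge1$ and $\rho_{i-1}=\rho_{j-1}$. The claim then follows by induction, because the operation preserves inclusions. So there are at most $\dim V$ lines of each parity, and the process stops at a terminal step $\rho_m$.

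We construct the paths backwards. Choose $v_m\in(Q_m\cap E(\rho_m))\setminus P_m$. Given $v_{i+1}\in Q_{i+1}\setminus P_{i+1}$, there is some $v_i\in Q_i$ with $v_i\to_{\rho_i}v_{i+1}$, and necessarily $v_i\notin P_i$.

Next choose $\lambda_m$ to vanish on $P_m+E'(\rho_m)$ but not on $Q_m$. Suppose that $\lambda_{i+1}$ vanishes on $P_{i+1}$ but not on $Q_{i+1}$. It induces a functional on the step $\tilde\rho_i$, and hence a functional on $E(\rho_i)$. The latter vanishes on $P_i\cap E(\rho_i)$ but not on $Q_i\cap E(\rho_i)$. Let $\lambda_i$ be an extension of it to $V$ which vanishes on $P_i$.

\smallskip
\emph{Step 3: the index $m$ is even.}
If $m$ is odd, then $\rho_m=Z_\infty/B_\infty$. Since $\lambda_m(v_m)=1$, the reversed paths realize the word $\tilde\rho_{m-1},\dots,\tilde\rho_0,\rho_m$. By Step 1, $\rho_i=\tilde\rho_{m-1-i}$ for all $i<m$. For $i=(m-1)/2$ this says that a step is its own partner, which is false.

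\smallskip
\emph{Step 4: conclusion.}
Words with $m$ even correspond bijectively to standard complexes. The parameter $a_i$ is $-$ or $+$ according as $\rho_{i-1}$ is $V/\ker\omega$ or $\im\omega$. The parameter $b_i$ is $r$ or $-r$ according as $\rho_{i-1}$ is $B_r/B_{r-1}$ or $Z_{r-1}/Z_r$. A standard complex realizes its own word, by the paths $(t_i)$ and $(t_i^*)$. So uniqueness follows from Step 1.

Let $S$ correspond to the word realized by $D$. Lift $v_0$ to a cycle. Lift each pair $v_{2i-1},v_{2i}$, in the appropriate order, to elements with $\d y=u^rz$. Sending $t_i$ to the lift of $v_i$ defines a local map $S\to D$.

A covector path for $D$ is a vector path for the dual complex $D^*=\Hom(D,\Lambda)$, for the word in which each non-terminal step is replaced by its partner. This is the word of $S^*$. So we obtain a local map $S^*\to D^*$, whose dual is a local map $D\to S$.
\end{proof}

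Define $\phi_j(D)$ to be $\phi_j$ of the standard complex locally equivalent to $D$. The maps in Theorem~\ref{thm:DHST} preserve gradings and go in both directions, so they induce isomorphisms on $H/\mathrm{torsion}$. They are therefore local maps in the present sense. It follows that
\begin{equation}\label{eq:additive}
\phi_j(D\otimes D')=\phi_j(D)+\phi_j(D')
\end{equation}
for all ungraded almost iota-complexes $D$ and $D'$.

\subsection{The almost iota-complex of a knot}

Let $C=\cCFK(K)$. Since $C$ is reduced, the differential of $C^u$ is divisible by $u$. Put
\[
\d'=u^{-1}\d .
\]
This is a differential on $C^u$ which preserves $\delta$. Any equivariant or skew-equivariant chain map between reduced complexes induces an $\bF[u]$-linear chain map for $\d'$. A homotopy $H$ for $\d$ gives the homotopy $uH$ for $\d'$. The purpose of $\d'$ is to remove the correction terms in \ref{K1} and \ref{K2}.

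\begin{lem}\label{lem:Phi}
The map $\Phi$ is null-homotopic on $(C^u,\d')$.
\end{lem}

\begin{proof}
Define $R$-linear maps $H$ and $\Pi$ on the generators of $C$ as follows. Let $H(x)=\lfloor\grw(x)/2\rfloor\, x$, and let $\Pi$ be the projection onto the even generators. If $\scU^a\scV^by$ is a term of $\d x$, then $\grw(y)=\grw(x)-1+2a$. So $\lfloor\grw(x)/2\rfloor+\lfloor\grw(y)/2\rfloor$ is congruent modulo $2$ to $a$ when $x$ is odd, and to $a+1$ when $x$ is even. Thus
\[
\d H+H\d=\scU\Phi+\d\Pi .
\]
Setting $\scU=\scV=u$ and dividing by $u$ gives $\Phi=\d'H+H\d'+\d'\Pi$.

Now choose a homogeneous basis $x,y_i,z_i$ of $C^u$ with $\d' x=0$ and $\d' y_i=u^{m_i}z_i$, where $m_i\ge0$. Let $H'$ be the projection onto the span of the even $y_i$. Then $\d'\Pi=\d'H'+H'\d'$, which proves the lemma.
\end{proof}

Let $D(K)$ be obtained from $(C^u\otimes\Lambda,\d')$ by discarding the contractible summands, namely those with $m_i=0$. Then $D(K)/uD(K)$ is the homology of $(C^u/u,\d')$. Let $\omega$ be the map induced on it by $\id+\iota_K$. By \ref{K1} and Lemma~\ref{lem:Phi} we have $\omega^2=0$, so $D(K)$ is an ungraded almost iota-complex. Define
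\[
\theta_j(K)=\phi_j(D(K)).
\]

\begin{prop}\label{prop:theta}
Each $\theta_j$ is a homomorphism $\cC\to\Z$. If $K$ has unknotting number at most $c$, then $\theta_j(K)=0$ for all $j\ge2c$.
\end{prop}

\begin{proof}
The maps in \ref{K3} induce chain maps for $\d'$ which commute with $\iota_K$ up to homotopy. The module $H(C^u)/\mathrm{torsion}\cong\bF[u]$ is the same for $\d$ and for $\d'$. On this module the two maps are nonzero and preserve $\delta$. Since they go in opposite directions, both are isomorphisms. So the local equivalence class of $D(K)$ is a concordance invariant. The same argument shows that it is independent of the reduced model.

A tensor product of reduced complexes is reduced, and its differential $\d'$ is the tensor product of the differentials $\d'$. By Lemma~\ref{lem:Phi}, the term $\Psi\otimes\Phi$ in \ref{K2} is null-homotopic for $\d'$. Hence $D(K\#K')$ is locally equivalent to $D(K)\otimes D(K')$. Additivity now follows from \eqref{eq:additive}.

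If $K$ and $K'$ differ by a crossing change, then multiplication by $\scU\scV$ on $\cCFK(K)$ factors through $\cCFK(K')$ up to homotopy; this follows from the crossing change maps of Alishahi and Eftekhary \cite{AE}. So if $K$ has unknotting number at most $c$, then $u^{2c}$ annihilates the torsion in $H(C^u,\d)$. This gives $m_i\le 2c-1$ for all $i$. The steps $B_j/B_{j-1}$ and $Z_{j-1}/Z_j$ of $D(K)$ then vanish for $j\ge2c$. They cannot occur in a realized word, because $\lambda_i(v_i)=1$ along its paths.
\end{proof}

\begin{prop}\label{prop:standard}
For $n\ge2$, the complex $D(K_n)$ is locally equivalent to the standard complex $C(-,n-1)$.
\end{prop}

\begin{proof}
Let $V=D(K_n)/uD(K_n)$. It is graded by $\delta$ and by parity, and $\omega$ preserves both gradings. We use the notation of Proposition~\ref{prop:complex} and set $e=b_0+b_{-1}$.

The pairs $y_i,z_i$ of that proposition cancel in $V$, and $\d't=u^{n-1}e$ vanishes modulo $u$. So the part of $V$ with $\delta=0$ is spanned by $b_0$ and $e$. The odd part of $V$ with $\delta=1-n$ is spanned by $t$.

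Choose a homogeneous basis of $C^u$ as in the proof of Lemma~\ref{lem:Phi}. Exactly one odd basis element in grading $\delta=1-n$ survives to $D(K_n)$. Call it $t_2$. It differs from $t$ by a cycle, so $\d't_2=u^{n-1}e$. Hence $t_1=e$ is also a basis element. The other basis element $t_0$ with $\delta=0$ is $b_0$ or $b_0+e$. It is a nontorsion cycle, so it is the generator $x$.

Thus $t_0,t_1,t_2$ span a direct summand of $D(K_n)$ with torsion complement in homology. The summand and its complement occupy different gradings of $V$, so the splitting is $\omega$-invariant modulo $u$.

It remains to compute $\omega$ on this summand. Since $\omega$ is nilpotent and $t_2$ is alone in its grading, $\omega t_2=0$. There are no generators with $\delta>0$, so the $\delta=0$ parts of $C$, $C^u$ and $V$ coincide. On this two-dimensional space $\iota_K$ is invertible. It fixes $e$, which is the only nonzero torsion class there. By Proposition~\ref{prop:involution} it does not fix $b_0$. Hence $\omega t_0=t_1$ and $\omega t_1=0$. The summand is therefore $C(-,n-1)$, and the inclusion and projection are local maps.
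\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:size}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:bipolar}, each $K_n$ lies in $\cT_\omega$. By Proposition~\ref{prop:theta}, the $\theta_j$ assemble to a homomorphism
\[
\theta\colon\cC\to\bigoplus_{j\ge1}\Z .
\]
By Proposition~\ref{prop:standard}, $\theta(K_n)$ is the $(n-1)$st standard basis vector. Sending that vector to $K_n$ therefore defines a section of $\theta$ with image in $\cT_\omega$. So $\cC$ is the direct sum of $\ker\theta$ and a free abelian group with basis $\{K_n\}_{n\geq2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Proposition~\ref{prop:involution} and \eqref{eq:JZ} give
\[
\frac{n-1}{2}\le\underline V_0(K_n)\le\frac{g_4(K_n)+2}{2},
\]
which proves (1). By Proposition~\ref{prop:theta}, the homomorphism $(\theta_j)_{j\ge2c}$ descends to $\cC/\cC_c$. It sends the knots $K_n$ with $n>2c$ to a basis of $\bigoplus_{j\ge2c}\Z$. These knots thus span a direct summand of $\cC/\cC_c$, and of every subgroup which contains them. This proves (2).
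\end{proof}

\end{document}
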